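# Every countable sofic group embeds in a simple sofic Kazhdan group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thom constructed a sofic Kazhdan group that is not residually finite, and hence lacks Kirchberg's factorization property. We prove that every countable sofic group embeds in an infinite simple sofic Kazhdan group. We also construct a finitely presented sofic Kazhdan group that is not residually finite. By a theorem of Alekseev and Thom, this disproves the conjecture of Hayes and Kunnawalkam Elayavalli on sofic embeddings with ergodic centralizer.

## 1. Introduction

A *Kazhdan group* is a countable group with property (T). LEF means locally embeddable into finite groups.

### Previous results

Kirchberg [Ki] proved that a Kazhdan group has the factorization property if and only if it is residually finite. Thom [T] constructed two examples:

1. an LEF Kazhdan group without the factorization property;
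2. a finitely presented hyperlinear Kazhdan group that is not initially subamenable.

The first has many finite quotients and is not finitely presented. Burton and Juschenko [BJ] recently proved that the second, in its dyadic version, is not sofic. Cornulier [C] and Kar–Nikolov [KN] found sofic groups that are not initially subamenable, but these are not Kazhdan.

Alekseev and Thom [AT] proved that a Kazhdan group is LEF if it has a sofic embedding whose centralizer acts ergodically on the Loeb space. Hayes and Kunnawalkam Elayavalli had conjectured that every sofic group has such an embedding (see [AT, Conjecture 1.1]). To my knowledge, no sofic Kazhdan group was known that is not LEF; see the review of examples in [AT].

As for embeddings, Mimura [M] showed that every countable residually finite group embeds in a residually finite Kazhdan group. Following Ozawa, Pestov [P, Open question 9.1] asked whether an infinite simple Kazhdan group can be hyperlinear or sofic. Sauer and Schesler [SS] proved that the simple groups $nV$ are Kazhdan for large $n$, but these groups are not hyperlinear.

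### New results

**Theorem A.** *Every countable sofic group embeds in an infinite simple sofic Kazhdan group.*

**Theorem B.** *There is a finitely presented sofic Kazhdan group that is not residually finite. It is neither LEF nor initially subamenable.*

By Kirchberg's theorem, none of these groups has the factorization property.

**Corollary C.** *There are $2^{\aleph_0}$ pairwise non-isomorphic simple sofic Kazhdan groups that are not initially subamenable. These groups, and the group of Theorem B, are counterexamples to the conjecture of Hayes and Kunnawalkam Elayavalli.*

The construction also gives an infinite simple LEF Kazhdan group (Remark 6.2). I recall an informal construction of such groups from elementary matrices over crossed products of minimal subshifts, for which I have no reference. I therefore claim no priority for this special case, or for the bare positive answer to the Ozawa–Pestov question. Theorems A and B cannot be obtained from LEF groups.

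I do not know whether Theorem A has a hyperlinear analogue, or whether an infinite simple sofic Kazhdan group can be finitely presented.

### Methods

The main tool for Theorem A is a property (T) criterion for groups of piecewise defined permutations (Proposition 3.1). Its proof squares a Laplacian indexed by the edges of a complete graph, as in [KKN]. Lemma 3.2 is an instance of the angle criterion of [DJ, EJ]. In Section 4 we realize arbitrary functions as commutators, an idea modelled on the centre of Thom's first example. The simplicity proof follows the usual argument for full groups; compare [N].

The proof of Theorem B is independent of Sections 3–6. Its finite models are in the spirit of the orbit approximations of [GKP].

## 2. Preliminaries

We write $[g,h]=ghg^{-1}h^{-1}$ and $[m]=\{1,\dots,m\}$. Elementary matrices are denoted $e_{ij}(r)$. Kazhdan groups are finitely generated and have finite abelianization. Property (T) passes to quotients, extensions and finite-index subgroups [BHV].

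### Quoted theorems

**(I)** *Let $R$ be a finitely generated unital ring, $T$ a finitely generated left $R$-module, and $n\ge3$. Then $T^n\rtimes \mathrm{EL}_n(R)$ is Kazhdan. The same holds for row vectors over a finitely generated right module.*

This combines property (T) for $\mathrm{EL}_n(R)$ [EJ, Theorem 1.1] with relative property (T) for $(R^2\rtimes\mathrm{EL}_2(R),R^2)$ [Ka].

**(II)** (Elek [E, Theorem 2], building on work of Weiss.) *Every countably infinite group has a free minimal action on a Cantor set $\mathcal X$ with the following property. Every free probability-preserving Borel action of the group on a standard Borel space admits an equivariant Borel map from an invariant conull set to $\mathcal X$.*

**(III)** (Krstić–McCool [KM].) *The group $\mathrm{EL}_n(\mathbb Z\langle x_1,\dots,x_k\rangle)$ over the free associative ring is finitely presented for $n\geq4$.*

### Rigid subsets

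Let $G$ be a countable group. Call $\Sigma\subseteq G$ *rigid in $G$* if
$$\sup_{g\in\Sigma}\|g\xi_k-\xi_k\|\to0$$
for every almost invariant sequence of unit vectors $\xi_k$ in every unitary representation of $G$. This is relative property (T) for subsets.

Finite sets and Kazhdan subgroups are rigid. So are subsets, finite unions and finite products of rigid sets.

For a subgroup $H$, let $P_H$ be the projection onto the $H$-fixed vectors. We have
$$\|\xi-P_H\xi\|\le\sup_{h\in H}\|h\xi-\xi\|\le2\|\xi-P_H\xi\|.$$
Thus $H$ is rigid if and only if $(1-P_H)\xi_k\to0$ for every almost invariant sequence.

### Ultraproducts

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. A *pseudofinite set* is an ultraproduct $A=\prod_\omega A_n$ of nonempty finite sets. Subsets and maps are *internal* if they are ultraproducts of subsets and maps. The normalized counting measures give the Loeb probability measure on $A$. Every measurable set differs from an internal set by a null set.

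Let $\mathfrak S(A)$ be the group of internal permutations of $A$, that is, the algebraic ultraproduct of the groups $\mathrm{Sym}(A_n)$. For $G\le\mathfrak S(A)$, let $\overline G$ be the quotient of $G$ by its elements of null support. A countable group is sofic if and only if it embeds in some $\overline{\mathfrak S(A)}$ [ES].

Put $\mathbb Z_\omega=\prod_\omega\mathbb Z/n\mathbb Z$, which contains $\mathbb Z$. Every family $(a_j)_{j\in\mathbb Z}$ in a pseudofinite set extends to an internal family indexed by $\mathbb Z_\omega$. Indeed, at level $n$ one uses representatives of the $a_j$ with $-n/2<j\le n/2$.

Let $\Gamma\le\mathfrak S(A)$ be countable, and let $\mathcal A$ be a countable $\Gamma$-invariant Boolean algebra of internal sets. We call $(\Gamma,\mathcal A)$

- *minimal* if every non-null $U\in\mathcal A$ has finitely many translates whose union is conull;
- *separating* if, for each $\gamma\in\Gamma$, almost every $a$ with $\gamma a\ne a$ is separated from $\gamma a$ by a member of $\mathcal A$.

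## 3. Two spectral estimates

Let $\Gamma$ be a countable group of permutations of a set $Y$, and let $\mathcal B$ be a countable $\Gamma$-invariant Boolean algebra of subsets of $Y$. Two groups act on $Y\times[m]$:

- the group $D=\Gamma^m$, by $d(y,i)=(d_iy,i)$;
- the group $C$ of $\mathcal B$-measurable maps $c:Y\to\mathrm{Sym}(m)$, by $c(y,i)=(y,c(y)i)$.

Put
$$G_m(\Gamma,\mathcal B)=\langle C,D\rangle .$$
For $s\in\mathrm{Sym}(m)$ and $U\in\mathcal B$, let $s_U\in C$ equal $s$ on $U$ and $1$ elsewhere.

**Proposition 3.1.** *Let $m\ge3$. If $\Gamma$ is Kazhdan and $C$ is rigid in $G=G_m(\Gamma,\mathcal B)$, then $G$ is Kazhdan.*

*Proof.* Fix a unitary representation of $G$. For an edge $e=\{i,j\}$ of the complete graph on $[m]$, put
$$C_e=\{(ij)_U:U\in\mathcal B\},\qquad \Delta_e=1-P_{C_e},\qquad \Delta=\sum_e\Delta_e .$$
The subgroups $C_e$ generate $C$.

*Step 1: triangles.* For a triangle $t$, let $\Delta_t$ be the sum of the $\Delta_e$ over its three edges. We claim that
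$$\Delta_t^2\ge\tfrac32\Delta_t. \tag{1}$$
Exhaust $\mathcal B$ by finite subalgebras. The corresponding projections converge strongly, so it suffices to prove (1) for a finite algebra, say with $r$ atoms. The three groups $C_e$ then generate $\mathrm{Sym}(3)^r$, and we may work in an irreducible representation of this group. Such a representation is a tensor product of trivial, sign and two-dimensional representations. Each $P_{C_e}$ is the tensor product of the corresponding projections.

If a sign factor occurs, then $\Delta_t=3$. If all factors are trivial, then $\Delta_t=0$. Otherwise there are $k\geq1$ two-dimensional factors, and the $P_{C_e}$ are rank-one projections onto unit vectors with pairwise inner product $c=(-1/2)^k$. The Gram matrix of these vectors has eigenvalues $1+2c$ and $1-c$, both at most $3/2$. So the sum of the three projections has norm at most $3/2$, and $\Delta_t\ge3/2$. This proves (1).

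For disjoint edges $e,f$, the projections $\Delta_e,\Delta_f$ commute, so their product is positive. Two adjacent edges lie in a unique triangle, and each edge lies in $m-2$ triangles. Summing over ordered pairs gives
$$\sum_{e\ne f}\Delta_e\Delta_f\ \ge\ \sum_t(\Delta_t^2-\Delta_t)\ \ge\ \frac{m-2}{2}\,\Delta. \tag{2}$$

*Step 2: averaging over $D$ preserves the cross terms.* Let $P=P_D$, let $\xi$ be a $D$-fixed vector, and put $\eta_e=\Delta_e\xi$. For $e=\{i,j\}$, the group $D_e=\{d\in D:d_i=d_j\}$ normalizes $C_e$. It therefore fixes $\eta_e$.

Given $e\ne f$, choose $k\in f\setminus e$. Let $\Gamma^{(k)}$ be the $k$-th factor of $D$, and put $P_k=P_{\Gamma^{(k)}}$. Since $\Gamma^{(k)}$ is normal in $D$, the vector $P_k\eta_f$ is fixed by $\Gamma^{(k)}D_f=D$. Hence $P_k\eta_f=P\eta_f$. Since $\Gamma^{(k)}\le D_e$, we also have $P_k\eta_e=\eta_e$. Thus
$$\langle P\eta_e,P\eta_f\rangle=\langle\eta_e,P_k\eta_f\rangle=\langle\eta_e,\eta_f\rangle .$$
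Discarding the diagonal terms and using (2), we get
$$\|P\Delta\xi\|^2\ge\sum_{e\ne f}\langle\eta_e,\eta_f\rangle\ge\frac{m-2}{2}\langle\Delta\xi,\xi\rangle.$$
So the positive operator $B=P\Delta P$ on the range of $P$ has spectrum in $\{0\}\cup[\frac{m-2}2,\infty)$.

*Step 3.* Suppose that $\xi_k$ is an almost invariant sequence of unit vectors. Since $D$ and $C$ are rigid, $P\xi_k-\xi_k\to0$ and $\Delta\xi_k\to0$. Hence $0$ lies in the spectrum of $B$. Being isolated, it is an eigenvalue. A corresponding eigenvector is fixed by $D$ and by every $C_e$, hence by $G$. ∎

From now on, $F$ is the field with eight elements.

**Lemma 3.2.** *Let $M$ be a countable $F$-vector space of functions $Y\to F$ that contains the constants. Let $\mathcal B$ be the Boolean algebra generated by their level sets. Suppose that the group $H$ of $\mathcal B$-measurable maps $Y\to\mathrm{SL}_3(F)$ is a subgroup of a countable group $G$. If $e_{12}(M)$, $e_{23}(M)$ and $e_{31}(M)$ are rigid in $G$, then so is $H$.*

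*Proof.* The indicator of $\{f=c\}$ is $1-(f-c)^7$. So $M$ generates the ring of all $\mathcal B$-measurable functions $Y\to F$. The relations $[e_{ij}(f),e_{jk}(g)]=e_{ik}(fg)$ now show that the three given subgroups generate $H$.

In a unitary representation, let $P_1,P_2,P_3$ be the projections onto their fixed spaces. Put $\Delta_i=1-P_i$ and $\theta=8^{-1/2}$. We claim that
$$(\Delta_i+\Delta_j)^2\ge(1-\theta)(\Delta_i+\Delta_j)\qquad(i\ne j). \tag{3}$$

By symmetry, take $(i,j)=(1,2)$. By strong convergence, we may replace $M$ by a finite-dimensional subspace $M_0$. We may then work in an irreducible representation of the finite group $\langle e_{12}(M_0),e_{23}(M_0)\rangle$. The commutators $e_{13}(fg)$ are central in this group, so they act by scalars $\chi(fg)$. The set
$$K=\{f\in M_0:\chi(fg)=1\text{ for all }g\in M_0\}$$
is an $F$-subspace.

If $K=M_0$, then $P_1$ and $P_2$ commute, and (3) holds. Otherwise $|K|/|M_0|\le1/8$. For $f\notin K$ we have $P_2e_{12}(f)P_2=0$, so
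$$\|P_1P_2\|^2=\|P_2P_1P_2\|\le1/8.$$
Hence $\|P_1+P_2\|\le1+\theta$ and $\Delta_1+\Delta_2\ge1-\theta$. This proves (3).

Put $\Delta=\Delta_1+\Delta_2+\Delta_3$. Summing (3) gives $\Delta^2\ge(1-2\theta)\Delta$. Since $\ker\Delta$ is the space of $H$-fixed vectors, it follows that $\Delta\ge(1-2\theta)(1-P_H)$. As $1-2\theta>0$, the lemma follows. ∎

## 4. Extending a Kazhdan action

The next proposition shows that the hypothesis of Proposition 3.1 can always be arranged after passing to an extension.

**Proposition 4.1.** *Let $A$ be pseudofinite, let $\Gamma\le\mathfrak S(A)$ be Kazhdan, and let $\mathcal A$ be a countable $\Gamma$-invariant algebra of internal sets. Then there are a pseudofinite set $W$, a Kazhdan group $\Gamma_1\le\mathfrak S(Y)$, where $Y=A\times W$, and a countable $\Gamma_1$-invariant algebra $\mathcal B$ of internal subsets of $Y$, such that:*

**(a)** *$\gamma\times\mathrm{id}\in\Gamma_1$ for all $\gamma\in\Gamma$, and $U\times W\in\mathcal B$ for all $U\in\mathcal A$;*

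**(b)** *every $U\in\mathcal B$ is a disjoint union $U'\sqcup gU'$, with $U'\in\mathcal B$, $g\in\Gamma_1$ and $g^2=1$;*

**(c)** *$G_m(\Gamma_1,\mathcal B)$ is Kazhdan for all $m\ge73$;*

**(d)** *if $(\Gamma,\mathcal A)$ is minimal and separating, then so is $(\Gamma_1,\mathcal B)$.*

*Proof.* **Construction.** Let $\mathcal O$ be the countable space of $\mathcal A$-measurable functions $A\to F$. Choose a sequence $(f_j)_{j\in\mathbb Z}$ in $\mathcal O$ in which every finite sequence of elements of $\mathcal O$ occurs infinitely often as a consecutive block. Extend it to an internal family of functions indexed by $\mathbb Z_\omega$.

The pseudofinite group $I=\mathfrak S(A)\times\mathbb Z_\omega$ contains the finitely generated subgroup $\Lambda=\Gamma\times\mathbb Z$. Let $V$ be the pseudofinite vector space of internal functions $I\to F$. It is a left module over the finitely generated ring $R=F[\Lambda]$, via
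$$(\lambda v)(x)=v(x\lambda).$$

Define two internal maps $\delta,u:A\to V$. The map $\delta$ is constant, and its value is the indicator of the identity of $I$. The map $u$ is given by
$$u(a)(h,j)=f_j(ha).$$
Let $T=R\delta+Ru$, a finitely generated module of maps $A\to V$. It has three properties:

- $R\delta$ consists of the constant maps whose value has finite support contained in $\Lambda$.
- $T$ is invariant under precomposition with $\Gamma$, because $u(\gamma a)=(\gamma,0)u(a)$.
- For $\tau\in T$ and $\lambda\in\Lambda$, the function $a\mapsto\tau(a)(\lambda)$ lies in $\mathcal O$.

Put $W=V^3$. Let $\Gamma_1$ consist of the internal permutations
$$(a,w)\longmapsto(\gamma a,\ rw+\tau(a)),\qquad \gamma\in\Gamma,\ r\in\mathrm{EL}_3(R),\ \tau\in T^3. \tag{4}$$
This group is a quotient of $(T^3\rtimes\mathrm{EL}_3(R))\rtimes\Gamma$, so it is Kazhdan by (I).

Call the functions $(a,w)\mapsto w_i(\lambda)$, for $i\in[3]$ and $\lambda\in\Lambda$, the *coordinates*. Let $M_{\rm lin}$ be their linear span. It consists of the functions
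$$\ell_\rho(a,w)=(\rho w)(1,0),$$
where $\rho\in R^3$ is a row vector. Put $M=M_{\rm lin}+\mathcal O$, viewed as a space of functions on $Y$. It is $\Gamma_1$-invariant by the third property of $T$. Let $\mathcal B$ be the algebra generated by its level sets. Then (a) holds.

**Proof of (b).** Membership in $U$ depends only on $a$ and on finitely many coordinates. Choose a coordinate $w_1(\lambda)$ that is not among them. Let $g$ be the translation that adds $1$ to this coordinate. Choose an additive map $\psi:F\to\mathbb F_2$ with $\psi(1)=1$, and take
$$U'=U\cap\{\psi(w_1(\lambda))=0\}.$$

**Proof of (c).** Put $G=G_m(\Gamma_1,\mathcal B)$. The simple group $\mathrm{SL}_3(F)$ acts faithfully on the $73$ points of the projective plane over $F$. We use this action to embed it in $\mathrm{Alt}(m)$. The group $H$ of Lemma 3.2 then becomes a subgroup of $C$. Embed $\Gamma_1$ diagonally in $D$, so that $g^{-1}cg=c\circ g$ for $g\in\Gamma_1$ and $c\in C$.

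For $r\in\mathrm{EL}_3(R)$ we have $\ell_\rho\circ r=\ell_{\rho r}$. Hence each subgroup $e_{ik}(M_{\rm lin})$ of $H$ lies in a homomorphic image of $R^3\rtimes\mathrm{EL}_3(R)$ inside $G$. It is rigid by (I).

Now let $f\in\mathcal O$, say $f=f_j$. Let $\ell$ be the coordinate $w_1(1,j)$, and let $t\in\Gamma_1$ be the translation by $(u,0,0)$. Then $\ell\circ t-\ell=f$, so
$$e_{ik}(f)=t^{-1}e_{ik}(\ell)\,t\,e_{ik}(-\ell).$$
The element $t$ does not depend on $f$. Thus $e_{ik}(\mathcal O)$ is rigid, and so is $e_{ik}(M)$. By Lemma 3.2, $H$ is rigid.

Every element of $\mathrm{Alt}(m)$ is a product of conjugates of elements of $\mathrm{SL}_3(F)$. Therefore $\{s_U:U\in\mathcal B\}$ is rigid for every even permutation $s$.

To treat transpositions, write $U=U'\sqcup gU'$ as in (b), and put $d=(1,1,g,g,1,\dots,1)\in D$. Then
$$(12)_U=d\,\big((12)(34)\big)_{U'}\,d^{-1}\,\big((12)(34)\big)_{gU'}. \tag{5}$$
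Since $D$ is rigid, it follows that $\{s_U:U\in\mathcal B\}$ is rigid for every $s\in\mathrm{Sym}(m)$.

Finally, each $c\in C$ is the product of the $m!$ elements $s_{c^{-1}(s)}$. So $C$ is rigid, and Proposition 3.1 applies.

**Proof of (d).** A non-null member of $\mathcal B$ contains a set $U_0\times W_0$, where $U_0\in\mathcal A$ is non-null and $W_0$ is defined by prescribing finitely many coordinates. Finitely many translates of this set by $(R\delta)^3$ cover $U_0\times W$. Finitely many $\Gamma$-translates of $U_0\times W$ cover almost all of $Y$. This proves minimality.

For separation, let $g$ be as in (4). Almost all points with $\gamma a\ne a$ are separated from their images by hypothesis.

Suppose that $r\ne1$. Let $\rho$ be a nonzero row of $r-1$, say the $i$-th. If $(a,w)$ is not separated from its image, then
$$(\rho w)(1,j)=-\tau_i(a)(1,j)\qquad\text{for all }j\in\mathbb Z.$$
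The left sides are nonzero linear combinations of coordinates. Infinitely many of them involve pairwise disjoint sets of coordinates. Any $k$ of these equations define a set of measure $8^{-k}$. So the points not separated from their images form a null set.

It remains to treat $r=1$. For almost every $a$, the algebra $\mathcal A$ separates the points of the orbit $\Gamma a$. It suffices to prove, for such $a$ and all $\tau\in T$, that
$$\tau(a)|_\Lambda=0\quad\Longrightarrow\quad\tau(a)=0. \tag{6}$$
Collecting terms, we can write
$$\tau(a)(h,j)=v(h,j)+\sum_{k\in J}\sum_{b\in E}c_{k,b}\,f_{j+k}(hb)\qquad((h,j)\in I).$$
Here $J\subset\mathbb Z$ and $E\subseteq\Gamma a$ are finite, $c_{k,b}\in F$, and $v$ has finite support contained in $\Lambda$.

Fix $k\in J$ and $b\in E$. Choose $f\in\mathcal O$ equal to $1$ at $b$ and to $0$ on $E\setminus\{b\}$. There are infinitely many $j\in\mathbb Z$ with $f_{j+k}=f$ and $f_{j+k'}=0$ for all $k'\in J\setminus\{k\}$. Choose one with $v(1,j)=0$. Then $\tau(a)(1,j)=c_{k,b}$.

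So if $\tau(a)$ vanishes on $\Lambda$, all the $c_{k,b}$ vanish. Then $\tau(a)=v$ is supported in $\Lambda$, and is therefore zero. This proves (6). ∎

## 5. Embedding in a sofic Kazhdan group

**Proposition 5.1.** *For every countable sofic group $Q$, there are a pseudofinite set $A$ and a Kazhdan group $\Gamma\le\mathfrak S(A)$ such that $Q$ embeds in $\overline\Gamma$ and every element of $\Gamma$ has null or conull support.*

*Proof.* Choose an embedding of $Q$ in $\overline{\mathfrak S(X)}$, for some pseudofinite set $X$, and choose lifts $\sigma_q\in\mathfrak S(X)$. Every permutation of a finite set is a product of two permutations of square one. So there are $\alpha_j\in\mathfrak S(X)$, for $j\in\mathbb Z$, with $\alpha_j^2=1$, such that each $\sigma_q$ is a product of two of them. Extend this family internally to $\mathbb Z_\omega$.

*Step 1: realize the $\alpha_j$ on a subset of a Kazhdan action.* Let $V_0$ be the space of internal functions $X\times\mathbb Z_\omega\to\mathbb F_2$. Let $t$ and $z$ be the permutation operators on $V_0$ induced by
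$$(x,j)\mapsto(x,j+1)\qquad\text{and}\qquad(x,j)\mapsto(\alpha_jx,j).$$
Let $p$ be the coordinate projection onto $X\times\{0\}$. Let $R_0$ be the ring generated by $t,t^{-1},z,p$.

For $j\in\mathbb Z$, the element
$$u_j=t^{-j}zt^jp+1-p\in R_0$$
is the permutation operator that acts as $\alpha_j$ on $X\times\{0\}$ and trivially elsewhere. By Whitehead's lemma, $\gamma_j=\mathrm{diag}(u_j,u_j^{-1},1)$ belongs to the Kazhdan group $\Gamma_0=\mathrm{EL}_3(R_0)$.

This group acts internally on $A_0=V_0^3$. Identify $X$ with an internal subset of $A_0$ by $x\mapsto(\mathbf 1_{(x,0)},0,0)$. Then $\gamma_j$ preserves $X$ and restricts to $\alpha_j$ on it.

*Step 2: remove the action outside that subset.* Apply Proposition 4.1 to $\Gamma_0$ and the algebra generated by the translates of $X$. We obtain a Kazhdan group $G=G_{73}(\Gamma_1,\mathcal B)$ of internal permutations of
$$Y'=A_0\times W\times[73].$$
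Put $E=X\times W\times\{1,2\}$ and $d=(\gamma_j\times\mathrm{id},1,\dots,1)$. The commutator $[d,(12)_{X\times W}]$ acts as $\alpha_j\times\mathrm{id}$ on $X\times W\times\{1\}$, as $\alpha_j^{-1}\times\mathrm{id}$ on $X\times W\times\{2\}$, and trivially elsewhere.

Since $\alpha_j=\alpha_j^{-1}$, the group $G$ contains, for each $q\in Q$, an element $\tilde\sigma_q$ that acts as $\sigma_q\times\mathrm{id}$ on $E$ and trivially outside $E$.

*Step 3: rescale.* Write $Y'=\prod_\omega Y'_n$ and $E=\prod_\omega E_n$, with $E_n\subseteq Y_n'$ nonempty. For each $g\in G$, fix representatives $g_n$. Put
$$\varepsilon_n=\frac{|E_n|}{|Y_n'|},\qquad \beta_n(g)=\frac{|\operatorname{supp}g_n|}{|E_n|},\qquad K=\{g\in G:\lim_\omega\beta_n(g)=0\}.$$

There are integers $r_n\to_\omega\infty$ such that $r_n\beta_n(g)\to_\omega0$ for every $g\in K$. To see this, enumerate $K$ as $g^{(1)},g^{(2)},\dots$. Let $r_n$ be the largest $r\le n$ such that $\beta_n(g^{(i)})\le r^{-2}$ for all $i\le r$, or $1$ if there is no such $r$.

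Put $k_n=\lceil r_n/\varepsilon_n\rceil$. Let $\Gamma$ be the image of $G$ under the diagonal action on $A=\prod_\omega(Y'_n)^{k_n}$. At level $n$, the proportion of points fixed by $g$ is
$$(1-\varepsilon_n\beta_n(g))^{k_n}.$$
For $g\in K$, this is at least $1-(r_n+1)\beta_n(g)$, which tends to $1$ along $\omega$. For $g\notin K$, it is at most $\exp(-r_n\beta_n(g))$, which tends to $0$. So every support is null or conull, and $\overline\Gamma=G/K$.

For any word in the $\tilde\sigma_q$, the limit of $\beta_n$ is the measure of the support in $X$ of the same word in the $\sigma_q$. Hence $q\mapsto\tilde\sigma_qK$ is an injective homomorphism. ∎

## 6. Simplicity and the proof of Theorem A

**Proposition 6.1.** *Let $\Gamma\le\mathfrak S(A)$ be Kazhdan, and suppose that $(\Gamma,\mathcal A)$ is minimal and separating. Then $\overline\Gamma$ embeds in an infinite simple sofic Kazhdan group.*

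*Proof.* Take $(\Gamma_1,\mathcal B)$ from Proposition 4.1. Choose $m\ge73$ divisible by the order of the abelianization of $\Gamma_1$. Put $G=G_m(\Gamma_1,\mathcal B)$, and let $N$ be the normal closure of $C$ in $G$. It is generated by the $D$-conjugates of the elements $(ij)_U$.

In $G/N$, the $m$ commuting factors of $D$ are identified with each other. So $G/N$ is abelian, and
$$d\in N\quad\text{whenever }d\in D\text{ and }d_1\cdots d_m\in[\Gamma_1,\Gamma_1]. \tag{7}$$
Since $G$ is Kazhdan, $N$ has finite index and is Kazhdan. By (7) and the choice of $m$, it contains the diagonal copy of $\Gamma_1$.

Thus $\overline N$ is a sofic Kazhdan group containing $\overline\Gamma$. It is infinite, because it contains the translation group $(R\delta)^3$.

Let $K$ be a nontrivial normal subgroup of $\overline N$. We show that $K=\overline N$, working modulo null sets throughout.

*Step 1: $K$ contains a local three-cycle.* Take $1\ne k\in K$. There is a finite partition of $Y\times[m]$ into sets $U_0\times\{i\}$, with $U_0\in\mathcal B$, on each of which $k$ has the form $(y,i)\mapsto(gy,j)$ with $g\in\Gamma_1$. Choose a piece on which $k$ moves a non-null set of points.

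If $j\ne i$, put $U=U_0$. If $j=i$, then separation and the countability of $\mathcal B$ give $U_1\in\mathcal B$ such that $U=(U_0\cap U_1)\setminus g^{-1}U_1$ is non-null. In both cases, $E=U\times\{i\}$ is non-null and disjoint from $kE$.

If $x,x'\in\overline N$ are supported in $E$, then $kx^{-1}k^{-1}$ commutes with both. Hence
$$[x,x']=[[x,k],x']\in K. \tag{8}$$

Applying Proposition 4.1(b) twice, we find a non-null $U''\in\mathcal B$ and three disjoint translates $g_1U'',g_2U'',g_3U''$ inside $U$. Choose distinct indices $j_1,j_2,j_3$ different from $i$. For $r=1,2,3$, the involution that exchanges $(y,j_r)$ and $(g_ry,i)$ for all $y\in U''$ is a $D$-conjugate of $(i\,j_r)_{U''}$. So it lies in $N$.

These three involutions have disjoint supports. Their product conjugates the group
$$\{s_{U''}:s\in\mathrm{Sym}\{j_1,j_2,j_3\}\}$$
to a group supported in $E$. By (8) and normality, $(j_1j_2j_3)_{U''}\in K$.

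*Step 2: $K$ is the whole group.* Put
$$\mathcal I=\{U\in\mathcal B:s_U\in K\text{ for all }s\in\mathrm{Alt}(m)\}.$$
Since $\mathrm{Alt}(m)$ is simple, $U\in\mathcal I$ as soon as $s_U\in K$ for one nontrivial even $s$. In particular, $U''\in\mathcal I$.

For $U_1\subseteq U$ in $\mathcal B$, we have $[s_U,s'_{U_1}]=[s,s']_{U_1}$. So $\mathcal I$ is closed under passing to subsets in $\mathcal B$. It is also closed under disjoint unions, and hence under finite unions.

For $g\in\Gamma_1$, the element $(g,g,g,g^{-3},1,\dots,1)$ lies in $N$ by (7). It conjugates $(123)_U$ to $(123)_{gU}$. So $\mathcal I$ is $\Gamma_1$-invariant, and minimality gives $\mathcal I=\mathcal B$.

The element $d$ in (5) lies in $N$, by (7) and because $g^2=1$. So (5) shows that $K$ contains every $(12)_U$, and hence every $(ij)_U$.

Finally, for any $d\in D$, the conjugate $d(ij)_Ud^{-1}$ depends only on $d_i$ and $d_j$. By changing a third entry of $d$ and using (7), we may assume that $d\in N$. Thus $K$ contains all the generators of $\overline N$. ∎

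**Proof of Theorem A.** Replacing $Q$ by $Q\times\mathbb Z$, we may assume that $Q$ is infinite. Take $\Gamma\le\mathfrak S(A)$ from Proposition 5.1. There is an invariant conull set $A'\subseteq A$ on which the action of $\Gamma$ factors through a free action of $\overline\Gamma$.

For each $\gamma\in\Gamma$, choose an internal colouring $\kappa_\gamma:A\to[3]$ such that $\kappa_\gamma(\gamma a)\ne\kappa_\gamma(a)$ whenever $\gamma a\ne a$. This is possible because finite cycles are three-colourable. The map
$$A'\longrightarrow[3]^{\Gamma\times\overline\Gamma},\qquad a\longmapsto\big(\kappa_\gamma(\beta a)\big)_{\gamma,\beta},$$
is measurable and equivariant for the shift action of $\overline\Gamma$. It takes values in the free part of the shift.

Apply (II) to this free part, with the push-forward measure. We obtain a free minimal Cantor $\overline\Gamma$-space $\mathcal X$, and a measurable equivariant map $\varphi$ from an invariant conull subset of $A$ to $\mathcal X$.

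For each clopen $O\subseteq\mathcal X$, choose an internal set equal almost everywhere to $\varphi^{-1}(O)$. Let $\mathcal A$ be the countable $\Gamma$-invariant algebra that these sets generate. Every member of $\mathcal A$ is almost equal to the preimage of a clopen set.

The pair $(\Gamma,\mathcal A)$ is minimal because $\mathcal X$ is compact and minimal. It is separating because the action on $\mathcal X$ is free. Proposition 6.1 finishes the proof. ∎

**Remark 6.2.** Apply Proposition 6.1 with $A$ a single point and $\Gamma$ trivial. Every element of $N$ is then given by internal affine maps on finitely many pieces, each an affine subspace of finite codimension in a copy of $W$. If an element moves one point of a piece, it moves at least half of that piece. Hence $N\cong\overline N$. Since $N$ lies in an algebraic ultraproduct of finite groups, it is an infinite simple LEF Kazhdan group.

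## 7. A finitely presented example

### The group

Let $\Gamma=\mathrm{SL}_3(\mathbb Z[1/2])$. It is residually finite, Kazhdan [BHV], and finitely presented [BS]. Put
$$b=e_{12}(1),\qquad a=b^2,\qquad H=\langle a\rangle.$$
The matrix $\mathrm{diag}(2,1,1/2)$ conjugates $b$ to $a$.

Fix a finite symmetric generating set $S$ of $\Gamma$. Let $\mathcal W$ be the free monoid on letters $x_s$, for $s\in S$, and one further letter $y$. Let $R=\mathbb Z[\mathcal W]$ be the free associative ring on these letters.

The monoid $\mathcal W$ acts on the left of the set
$$\Omega=\Gamma\ \sqcup\ (\mathcal W\times H\backslash\Gamma)$$
by
$$x_s\cdot\gamma=s\gamma,\qquad y\cdot\gamma=(\varnothing,H\gamma),\qquad w'\cdot(w,H\gamma)=(w'w,H\gamma).$$
This action commutes with the obvious right action of $\Gamma$. So the free abelian group $M=\mathbb Z[\Omega]$ is an $(R,\mathbb Z\Gamma)$-bimodule. As a left $R$-module, it is generated by $v=1_\Gamma\in\Omega$.

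Put $E=\mathrm{EL}_4(R)$ and
$$G=M^4\rtimes(E\times\Gamma),\qquad (e,\gamma)\cdot m=e\,m\,\gamma^{-1}.$$
We show that $G$ satisfies Theorem B.

### Property (T) and finite quotients

The normal subgroup $M^4\rtimes E$ is Kazhdan by (I), and the quotient is $\Gamma$. So $G$ is Kazhdan.

The element $z=(yv,0,0,0)$ commutes with $a$. It does not commute with $b$, because $Hb\ne H$. In a finite quotient, the image of $b$ is conjugate to its square, so it has odd order. It is therefore a power of the image of $a$. Thus the nontrivial element $[z,b]$ dies in every finite quotient, and $G$ is not residually finite.

### Finite presentation

**Lemma 7.1.** *The group $R^4\rtimes E$ is finitely presented.*

*Proof.* Write $g\cdot z=gzg^{-1}$. Start with a finite presentation of $E$, which exists by (III). Adjoin commuting generators $z_1,\dots,z_4$ and the finitely many relations
$$e_{ij}(1)\cdot z_j=z_iz_j,\qquad e_{kl}(r)\cdot z_j=z_j\quad(l\ne j,\ \ r\text{ a letter or }1).$$
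Call the resulting group $P$. It maps onto $R^4\rtimes E$, with the $z_i$ going to the standard basis. We construct an inverse map.

The second relation holds for all $r\in R$. This follows by induction from $e_{kl}(rr')=[e_{kh}(r),e_{hl}(r')]$, with $h\notin\{j,k,l\}$.

Put $z_i^j(r)=(e_{ij}(r)\cdot z_j)z_j^{-1}$. Suppose that $j\ne l$ and $i,k\notin\{j,l\}$. Then $e_{ij}(r)$ and $e_{kl}(r')$ commute. Their product conjugates the commuting pair $(z_j,z_l)$ to $(e_{ij}(r)\cdot z_j,\ e_{kl}(r')\cdot z_l)$. Including the cases $r=0$ and $r'=0$, we obtain:
$$z_j\text{ and }z_i^j(r)\quad\text{commute with}\quad z_l\text{ and }z_k^l(r'). \tag{9}$$

For distinct $i,j,l$, apply $e_{ij}(r)$ to the identity $z_j=(e_{jl}(1)\cdot z_l)z_l^{-1}$. Using $e_{ij}(r)e_{jl}(1)=e_{il}(r)e_{jl}(1)e_{ij}(r)$, we get
$$e_{ij}(r)\cdot z_j=\big(e_{il}(r)\cdot(z_jz_l)\big)z_l^{-1}=z_j\,z_i^l(r).$$
By (9), it follows that $z_i^j(r)=z_i^l(r)$. Denote this element by $z_i(r)$.

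We may now choose the auxiliary index freely, which gives four facts.

- All the elements $z_i(r)$ commute, by (9).
- If $l\ne i$, then $e_{kl}(r')$ fixes $z_i(r)$. Indeed, for $j\notin\{i,k,l\}$ it commutes with both $e_{ij}(r)$ and $z_j$.
- Applying $e_{ij}(r')$ to $e_{ij}(r)\cdot z_j=z_i(r)z_j$ gives $z_i(r+r')=z_i(r)z_i(r')$.
- For $j\notin\{i,k\}$, we have
$$e_{ki}(r')\cdot z_i(r)=\big(e_{kj}(r'r)e_{ij}(r)\cdot z_j\big)z_j^{-1}=z_i(r)\,z_k(r'r).$$

So $(r_i)\mapsto\prod_i z_i(r_i)$ is an $E$-equivariant homomorphism $R^4\to P$. Since $z_i(1)=z_i$, it gives the required inverse. ∎

As a bimodule, $M$ has the presentation with generator $v$ and relations
$$x_sv=vs\quad(s\in S),\qquad yva=yv. \tag{10}$$
Indeed, the bimodule with this presentation is spanned by the elements $v\gamma$ and $wyv\gamma$, and the latter depend only on $w$ and $H\gamma$. These elements map to the basis $\Omega$ of $M$.

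Let $G'$ be the quotient of $(R^4\rtimes E)*\Gamma$ by the relations
$$[E,\Gamma]=1,\qquad s^{-1}z_1(1)s=z_1(x_s)\quad(s\in S),\qquad [a,z_1(y)]=1.$$
It is finitely presented, since the first relation need only be imposed on generators. It maps onto $G$.

Every $E$-invariant subgroup of $R^4$ has the form $L^4$ for a left ideal $L$, as one sees by applying the operators $e_{ij}(r)-1$. So the image of $R^4$ in $G'$ is $(M')^4$ for a cyclic left $R$-module $M'$. This image is generated by the $E$-conjugates of $z_1(1)$. By the relations, it is therefore normalized by $\Gamma$.

The action of $\Gamma$ on $(M')^4$ commutes with $E$. It thus commutes with the full matrix ring over $R$, which $E$ generates as a ring. So it comes from a bimodule structure on $M'$.

The generator of $M'$ satisfies (10). Hence the natural surjection $M'\to M$ is an isomorphism. Since $G'=(M')^4E\Gamma$, we conclude that $G'\cong G$.

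### Soficity

Define $\widetilde\Omega$, $\widetilde M$ and $\widetilde G$ as above, with the trivial group in place of $H$. There is a natural surjection $\widetilde G\to G$. We construct finite actions of $\widetilde G$ in which exactly the elements of its kernel move an asymptotically negligible proportion of the points.

For each $n$, choose a finite quotient $K_n$ of $\Gamma$ that is injective on
$$\{a^j\gamma:|j|\le2n,\ |\gamma|_S\le n\}.$$
Cut each cycle of left multiplication by $a$ on $K_n$ into intervals of length between $n$ and $2n$. Let $\mathcal P_n$ be the set of intervals, and write $[k]$ for the interval containing $k\in K_n$.

Let $\mathcal W$ act on $\Omega_n=K_n\sqcup(\mathcal W\times\mathcal P_n)$ by
$$x_s\cdot k=sk,\qquad y\cdot k=(\varnothing,[k]),\qquad w'\cdot(w,p)=(w'w,p).$$
Let $M_n$ be the quotient of $(\mathbb Z/n\mathbb Z)[\Omega_n]$ by the span of the elements $(w,p)$ with $|w|>n$. It is a finite left $R$-module.

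For $k\in K_n$, the map
$$\widetilde\Omega\to\Omega_n,\qquad \gamma\mapsto\gamma k,\qquad (w,\gamma)\mapsto(w,[\gamma k]) \tag{11}$$
is $\mathcal W$-equivariant. It induces an $R$-linear map $\pi_k:\widetilde M\to M_n$, and $\pi_k(m\gamma)=\pi_{\gamma k}(m)$. Consequently $\widetilde G$ acts on the finite set $K_n\times M_n^4$ by
$$(m,e,\gamma)(k,\xi)=\big(\gamma k,\ e\xi+\pi_{\gamma k}(m)\big).$$

Fix $g=(m,e,\gamma)\in\widetilde G$, and let $n\to\infty$.

*If $\gamma\ne1$,* then $g$ eventually has no fixed points.

*If $\gamma=1$ and $e\ne1$,* then $e$ eventually acts nontrivially on $M_n^4$. This is because $M_n$ contains the quotient of $R$ by $n$ and the words of length greater than $n$. So $g$ eventually fixes at most half of each fibre $\{k\}\times M_n^4$.

*If $\gamma=1$ and $e=1$,* then $g$ acts on the fibre over $k$ by translation by $\pi_k(m)$. For fixed $\beta,\beta'\in\Gamma$, there are two possibilities.

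- If $\beta'=a^j\beta$, then $[\beta k]=[\beta'k]$ for all but a proportion at most $|j|/n$ of the $k$.
- If $H\beta\ne H\beta'$, then for large $n$ we have $[\beta k]\ne[\beta'k]$ for all $k$, by the choice of $K_n$.

Thus, for a proportion $1-o(1)$ of the $k$, the map (11) makes exactly the same identifications on the finite support of $m$ as the map $\widetilde\Omega\to\Omega$. For these $k$ and for large $n$, we have $\pi_k(m)=0$ if and only if $m$ has trivial image in $M^4$.

It follows that an element of $\widetilde G$ has null support on $\prod_\omega(K_n\times M_n^4)$ if and only if its image in $G$ is trivial. So $G$ is sofic.

Finally, as observed in [T], a finitely presented initially subamenable group is residually amenable, and amenable quotients of Kazhdan groups are finite. Since $G$ is not residually finite, it is not initially subamenable, and in particular not LEF. This proves Theorem B. ∎

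## 8. Proof of Corollary C

Let $G$ be the group of Theorem B. There are $2^{\aleph_0}$ isomorphism classes of finitely generated sofic groups $Q$; by a theorem of P. Hall, this holds already for solvable groups. Apply Theorem A to each $Q\times G$.

A countable group has only countably many finitely generated subgroups. So the resulting simple groups fall into $2^{\aleph_0}$ isomorphism classes. Each contains $G$, so none is initially subamenable or LEF.

By [AT, Theorem A], a Kazhdan group that is not LEF has no sofic embedding with ergodic centralizer. ∎

## References

[AT] V. Alekseev and A. Thom, *Centralizers of sofic approximations of Kazhdan groups*, arXiv:2608.05362.

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[BJ] P. Burton and K. Juschenko, *The dyadic de Cornulier–Thom group is hyperlinear and nonsofic*, arXiv:2612.02968.

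[BS] A. Borel and J.-P. Serre, *Cohomologie d'immeubles et de groupes S-arithmétiques*, Topology 15 (1976).

[C] Y. Cornulier, *A sofic group away from amenable groups*, Math. Ann. 350 (2011).

[DJ] J. Dymara and T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[E] G. Elek, *Free minimal actions of countable groups with invariant probability measures*, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1805.11149.

[EJ] M. Ershov and A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[ES] G. Elek and E. Szabó, *Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property*, Math. Ann. 332 (2005).

[GKP] D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, *Soficity for group actions on sets and applications*, arXiv:2401.04945.

[Ka] M. Kassabov, *Universal lattices and unbounded rank expanders*, Invent. Math. 170 (2007).

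[Ki] E. Kirchberg, *Discrete groups with Kazhdan's property T and factorization property are residually finite*, Math. Ann. 299 (1994).

[KKN] M. Kaluba, D. Kielak and P. Nowak, *On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$*, Ann. of Math. 193 (2021).

[KM] S. Krstić and J. McCool, *Presenting $\mathrm{GL}_n(k\langle T\rangle)$*, J. Pure Appl. Algebra 141 (1999).

[KN] A. Kar and N. Nikolov, *A non-LEA sofic group*, Proc. Indian Acad. Sci. Math. Sci. 127 (2017).

[M] M. Mimura, *An extreme counterexample to the Lubotzky–Weiss conjecture*, arXiv:1809.08918.

[N] V. Nekrashevych, *Simple groups of dynamical origin*, Ergodic Theory Dynam. Systems 39 (2019).

[P] V. Pestov, *Hyperlinear and sofic groups: a brief guide*, Bull. Symbolic Logic 14 (2008).

[SS] R. Sauer and E. Schesler, with an appendix by F. Fournier-Facio, *Higher Brin–Thompson groups are Kazhdan*, arXiv:2610.09524.

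[T] A. Thom, *Examples of hyperlinear groups without factorization property*, Groups Geom. Dyn. 4 (2010), 195–208.
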